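\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\cO{{\mathcal O}}
\newcommand\dee{\partial}
\newcommand\alt{\mathrm{alt}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Szeg\H o coordinates and alternating covers]
{Szeg\H o coordinates, alternating covers, and the maximal alternating
extension of the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry the Szeg\H o coordinates of planar function theory over to
algebraic curves, and use them to show that every curve over a field of
characteristic zero has a map to the line, defined over that field, whose
arithmetic and geometric monodromy groups are both alternating. It follows
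that the compositum of the alternating extensions of $\Q$ is pseudo
algebraically closed, which answers a question of Fried, and that the
absolute Galois group of $\Q$ is an extension of $\prod_{n\ge5}A_n$ by a
free profinite group. We also prove, with no unproved hypothesis, that every
nonzero abelian variety over a number field gains rank in infinitely many
$A_n$-extensions for each large $n$.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The polynomial
$$f(x)=\int_0^x (s^m-1)^2\ ds,$$
of degree $n=2m+1$, is the model for everything in this paper. Its
derivative is a square, its critical points are triple points, and its
critical values are distinct. As a result, $f(x)-t$ has Galois group $A_n$
over $\C(t)$, and also over $\Q(t)$ when $(-1)^mn$ is a square. We will
find functions like this on every algebraic curve, without enlarging the
field of definition.

Throughout, $k$ is a field of characteristic zero, and $C$ is a smooth,
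projective, geometrically connected curve over $k$, with genus $g$ and
function field $K$. A function $f\in K$ of degree $n$ has an arithmetic
monodromy group, which is the Galois group of the normal closure of
$K/k(f)$. It also has a geometric monodromy group, defined in the same way
over $\bar k$. Both permute the $n$ sheets, and the first contains the
second. We call $f$ an {\it alternating cover\/} if both are equal to $A_n$.

A field $L$ is {\it pseudo algebraically closed}, or PAC, if every
geometrically integral variety over $L$ has an $L$-rational point. The
{\it maximal alternating extension\/} $k^{\alt}$ is the compositum of all
Galois extensions of $k$ whose group is some $A_n$ with $n\ge5$.

Fried and Jarden showed that every curve has a map to the line with both
monodromy groups symmetric. They deduced that the compositum of the
symmetric extensions of $\Q$ is PAC (see \cite[Chapter~18]{FJ}). From this
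circle of ideas, Fried and V\"olklein \cite{FV} obtained their description
of the absolute Galois group of $\Q$ as an extension of $\prod_{n\ge2}S_n$
by a free profinite group. Fried \cite{Fr} later raised the question of
whether $\Q^{\alt}$ is PAC. A general map to the line is of no use here,
since its discriminant defines a hyperelliptic curve of large genus.

Alternating covers were previously understood in two settings. When $C$ is
the line, they go back to Hilbert \cite{H} and Mestre \cite{M}, who both
made a derivative into a square or nearly a square. When $k=\C$, they were
found on the general elliptic curve by Fried, Klassen, and Kopeliovich
\cite{FKK}, on the general curve of genus at least three by Magaard and
V\"olklein \cite{MV}, and on every curve by Artebani and Pirola \cite{AP},
who used exact squares of spinors. The arguments over $\C$ rest on
Riemann's existence theorem or on solving systems of quadratic equations,
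and they do not keep the field of definition fixed. The recent solution of
Noether's problem for $A_n$ (see \cite{Sc,N}) parametrizes
$A_n$-extensions, but it does not produce points on a given curve. For
general background, see \cite{FJ} and \cite{Se}.

Our method comes from the theory of quadrature domains. Bell, Gustafsson,
and Sylvan \cite{BGS} call a conformal map $f$ a Szeg\H o coordinate if
$f'=h^2$ for an $h$ which extends to the double of the domain as a
meromorphic half-order differential. To remove the periods of $h^2$, they
add to $h$ a combination of functions $R_j$, taken from Gustafsson
\cite{G}, whose products $R_iR_j$ have no periods. The period equations for
such a correction are linear (see \cite[\S4]{BGS}). In that paper the linear
system is a first step, to be followed by the implicit function theorem. We
will arrange for it to be the only step, and a linear system can be solved
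over any field.

Fix a non-constant $x\in K$, and let $\Sigma$ be a finite set of closed
points of $C$ which includes all the zeros and poles of $dx$. We say that
$f\in K$ is a {\it Szeg\H o coordinate with poles on $\Sigma$\/} if its set
of poles is exactly $\Sigma$ and
$$df=h^2\,dx\qquad\text{for some }h\in K.$$
We call $f$ {\it simple\/} if each of its finite branch values in $\bar k$
has just one ramification point above it, and that point has index three.

The discriminant of an \'etale algebra means the determinant of its trace
form, taken modulo squares. It is trivial exactly when the Galois group
acts by even permutations. For a closed point $P$, let $k_P$ be the residue
field and let $\deg P=[k_P:k]$. Write
$dx=(b_Pz^{v_P}+\cdots)\,dz$ in a local parameter $z$, with $b_P\in k_P^*$.
Define classes in $k^*/k^{*2}$ by
$$\delta_P=\begin{cases}\disc(k_P/k)&\text{if $v_P$ is even,}\\
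N_{k_P/k}(b_P)&\text{if $v_P$ is odd,}\end{cases}
\qquad\qquad\delta(\Sigma)=\prod_{P\in\Sigma}\delta_P.$$
These do not depend on $z$. Let $\deg\Sigma=\sum_{P\in\Sigma}\deg P$, and
for a positive integer $e$, let $e^*=(-1)^{\lfloor e/2\rfloor}e$.

All of our results flow from the following pair of theorems.

\begin{thm}
\label{thm1}
Suppose that $f$ is a Szeg\H o coordinate with poles on $\Sigma$, and let
$e_P$ be the order of its pole at $P$. Then the discriminant of $K/k(f)$
is the class of the constant
$$\Delta=\delta(\Sigma)\prod_{P\in\Sigma}(e_P^*)^{\deg P}.$$
If $f$ is simple and $\Delta$ is a square in $k$, then $f$ is an
alternating cover.
\end{thm}

Thus the discriminant is decided at the poles. The second theorem says that
the orders of the poles are at our disposal.

\begin{thm}
\label{thm2}
There is a number $e_0$, depending only on $g$, $\deg x$, and
$\deg\Sigma$, with the following property. Suppose that an integer
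$e_P\ge e_0$ with $e_P\not\equiv v_P\pmod 2$ is given for each
$P\in\Sigma$. Then there is a simple Szeg\H o coordinate with poles on
$\Sigma$ whose pole at each $P$ has order $e_P$.
\end{thm}

Theorem~\ref{thm1} is proved in \S\ref{sec2} and Theorem~\ref{thm2} in
\S\ref{sec3}. Together they lead, in \S\ref{sec4}, to our main result.

\begin{thm}
\label{thm3}
Let $d$ be the least positive even integer which is the degree of a divisor
on $C$ defined over $k$. Then $C$ has an alternating cover of degree $n$
for every sufficiently large multiple $n$ of $2d$. If $C$ has a
$k$-rational point, then it has an alternating cover of degree $n$ for
every $n\ge n_0$, where $n_0$ depends only on $g$.
\end{thm}

Hilbert's irreducibility theorem turns covers into points, and this settles
Fried's question. Let $\widehat F_\omega$ denote the free profinite group
of countably infinite rank.

\begin{thm}
\label{thm4}
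If $k$ is a Hilbertian field of characteristic zero, then $k^{\alt}$ is
PAC. If $k$ is also countable, for instance a number field, then there is
an exact sequence
$$1\longrightarrow\widehat F_\omega\longrightarrow\Gal(\bar k/k)
\longrightarrow\prod_{n\ge5}A_n\longrightarrow1.$$
\end{thm}

Shafarevich's conjecture asks whether the absolute Galois group of $\Q$
becomes free after all abelian extensions are adjoined. Theorem~\ref{thm4}
shows that it does become free after adjoining a single extension with
group $A_n$ for each $n\ge5$, suitably chosen.

Several further facts hold for a Hilbertian field $k$ of characteristic
zero.

$\bullet$ Every geometrically integral variety of positive dimension over
$k$ has, for infinitely many $n$, a Zariski dense set of closed points of
degree $n$ whose residue fields have normal closures with group $A_n$.

$\bullet$ The field $k^{\alt}$ contains no proper Galois extension of $k$
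with solvable group. In particular, the only roots of unity in the PAC
field $\Q^{\alt}$ are $\pm1$.

$\bullet$ The field $k^{\alt}$ is Hilbertian, and every finite embedding
problem over it has a proper solution. If $k$ is countable, the absolute
Galois group of $k^{\alt}$ is $\widehat F_\omega$.

These facts and Theorem~\ref{thm4} are proved in \S\ref{sec5}. In
\S\ref{sec6} we turn to Mordell-Weil groups. Lemke Oliver and Thorne
\cite{LT} proved that an elliptic curve over $\Q$ gains rank in many
$S_n$-extensions. Im and K\"onig \cite{IK} proved that most elliptic curves
over $\Q$ gain rank in infinitely many $A_n$-extensions, provided that the
parity conjecture is true. For large $n$, we remove the conjecture and treat
all nonzero abelian varieties over all number fields (Theorem~\ref{thm5}).
Our method says nothing about small $n$, and we have made no effort to
minimize $n_0$.

\section{Proof of Theorem~\ref{thm1}}
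\label{sec2}

Let $f$ be a Szeg\H o coordinate of degree $n$ with poles on $\Sigma$, and
let $U=C-\Sigma$. Since $dx$ has neither zeros nor poles on $U$, the
function $h$ is regular there. At a geometric point of $U$ where $h$
vanishes to order $r$, the ramification index of $f$ is $2r+1$. Hence every
inertia group over a finite value is generated by a product of cycles of
odd length, which is an even permutation.

The affine line over $\bar k$ has no non-trivial connected unramified
covers, so these inertia groups generate the geometric monodromy group.
That group therefore lies in $A_n$, and the discriminant of $K/k(f)$ is a
square in $\bar k(f)$. Writing the discriminant as a constant times a monic
square free polynomial in $f$, we see that it is the class of a constant
$\Delta\in k^*$.

We compute $\Delta$ in the completion $k((\tau))$, where $\tau=1/f$. We have
$$K\otimes_{k(f)}k((\tau))=\prod_{P\in\Sigma}K_P,\qquad K_P=k_P((z)).$$
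Fix $P$ and put $e=e_P$. Write $f=\alpha z^{-e}+\cdots$, and let $\eta$ be
the leading coefficient of $h$. Comparing leading terms in $df=h^2\,dx$
gives
$$e\not\equiv v_P\pmod 2\qquad\text{and}\qquad -e\alpha=\eta^2b_P.$$
After multiplying $z$ by a power series with constant term one, we may
assume that $f=\alpha z^{-e}$. Then $K_P$ is generated over $k_P((\tau))$
by a root of $Z^e-\alpha\tau$. The discriminant of this polynomial is
$$(-1)^{e(e-1)/2}\,e^e\,(-\alpha\tau)^{e-1}.$$
Modulo squares, it equals $e^*$ when $e$ is odd, and it equals
$e^*b_P\tau$ when $e$ is even.

For a tower of fields $E_0\subset E_1\subset E_2$, discriminants satisfy
$$\disc(E_2/E_0)=\disc(E_1/E_0)^{[E_2:E_1]}\,N_{E_1/E_0}\disc(E_2/E_1).$$
We apply this to $k((\tau))\subset k_P((\tau))\subset K_P$ and obtain
$$\disc\bigl(K_P/k((\tau))\bigr)=
\begin{cases}\delta_P\,(e^*)^{\deg P}&\text{if $e$ is odd,}\\
\delta_P\,(e^*)^{\deg P}\,\tau^{\deg P}&\text{if $e$ is even.}\end{cases}$$
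The product of these classes over $P\in\Sigma$ is the class of $\Delta$.
A square in $k((\tau))$ has a leading coefficient which is a square in $k$,
and so the formula for $\Delta$ follows.

If $f$ is simple, then its geometric monodromy group is transitive and is
generated by $3$-cycles. Such a group is $A_n$ (see
\cite[Lemma~4.4.4]{Se}). If $\Delta$ is a square as well, then the
arithmetic monodromy group lies in $A_n$, and so $f$ is an alternating
cover. This proves Theorem~\ref{thm1}.

We will need one consequence for the fibers of $f$. If $D$ is a reduced
effective divisor, put $\disc D=\prod_{P\in D}\disc(k_P/k)$. Let
$\Phi(f,Y)$ be the minimal polynomial of a generator of $K$ over $k(f)$.
Its discriminant is $\Delta$ times the square of a rational function of
$f$. For all but finitely many $t\in k$, the fiber $f^{-1}(t)$ is reduced
and has coordinate ring $k[Y]/(\Phi(t,Y))$. Therefore
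\begin{equation}
\label{fiber}
\disc f^{-1}(t)=\Delta\qquad\text{for all but finitely many }t\in k.
\end{equation}

\section{Existence of simple Szeg\H o coordinates}
\label{sec3}

In this section we prove Theorem~\ref{thm2}. A quantity will be called
{\it bounded\/} if it has a bound depending only on $g$, $\deg x$, and
$\deg\Sigma$. For example, the numbers $|v_P|$ are bounded, because the
divisor of $dx$ has degree $2g-2$ and its polar part has degree at most
$2\deg x$.

Let $\cO$ be the ring of regular functions on $U=C-\Sigma$. It contains
$x$, and it is preserved by the derivation $\dee=d/dx$. Let
$H=\cO/\dee\cO$, and let $[u]$ denote the class in $H$ of $u\in\cO$. When
$k=\C$, this class amounts to the list of periods of $u\,dx$. Polynomials
in $x$ have class zero. Integration by parts gives
$[x^j\dee u]=-j[x^{j-1}u]$, and hence
\begin{equation}
\label{parts}
[x^j\dee^iu]=0\quad\text{for }0\le j<i,\qquad\qquad
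[x^i\dee^iu]=(-1)^i\,i!\,[u].
\end{equation}

Two remarks about poles will be used several times. First, if $u$ has a
pole of order $\mu>0$ at $P\in\Sigma$, then $\dee u$ has order
$-(\mu+v_P+1)$ there. Second, if $\mu\ge2g+1$, then the Riemann-Roch
theorem provides a function whose only pole is at $P$, of order $\mu$, with
any given leading coefficient in $k_P^*$.

Choose $a\in k$ so that the fiber $F=x^{-1}(a)$ lies in $U$. This fiber is
reduced, since $dx$ does not vanish on $U$. The powers of $x$ are going to
play the part of the functions $R_j$ of \cite{BGS}, and the next lemma
supplies a function against which they have independent periods.

\begin{lem}
\label{moments}
The dimension $N$ of $H$ over $k$ is finite and bounded. There is a
function $h_0\in\cO$, with poles of bounded order, such that $[h_0]=0$, the
classes $[xh_0],\dots,[x^Nh_0]$ form a basis of $H$, and $h_0$ takes
distinct values at the geometric points of $F$.
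\end{lem}

We postpone the proof of the lemma to the end of the section. Let the
integers $e_P$ be given, and put $m_P=(e_P+v_P+1)/2$.

We begin by adjusting the poles of $h_0$. Given integers $\mu_P\ge2g+1$,
there is a function $u\in\cO$ with a pole of order exactly $\mu_P$ at each
$P\in\Sigma$, namely a sum of functions with one pole each. Put
$$h_1=h_0+\dee^{N+1}\left((x-a)^{N+2}u\right).$$
Once $\mu_P$ exceeds a certain bounded number, the second term has a pole
of order $\mu_P+\kappa_P$ at $P$, where $\kappa_P$ is a bounded integer
that does not depend on $u$. We take $\mu_P=m_P-\kappa_P$. If the bounded
number $e_0$ is large enough, then this choice is allowed, and $m_P$ is
positive and greater than the orders of the poles of $h_0$ and $x^N$ at
$P$. So $h_1$ has a pole of order exactly $m_P$ at $P$. By (\ref{parts}),
we have $[x^jh_1]=[x^jh_0]$ for $0\le j\le N$. Also $h_1=h_0$ on $F$,
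because $h_1-h_0$ is divisible by $x-a$ in $\cO$.

We next remove the periods. Let
$$h=h_1+\sum_{j=1}^N c_jx^j,\qquad c_j\in k.$$
Since $[x^ix^j]=0$, the equation $[h^2]=0$ is the {\it linear\/} system
$$[h_1^2]+2\sum_{j=1}^Nc_j\,[x^jh_0]=0.$$
By Lemma~\ref{moments}, it has a unique solution in $k$. The resulting
function $h$ satisfies $[h^2]=0$ and $[h]=0$, and its poles have the orders
$m_P$. On $F$ it differs from $h_0$ by a constant, so it takes distinct
values at the geometric points of $F$.

The last property implies that
\begin{equation}
\label{gen}
k(x,h)=K.
\end{equation}
Otherwise $x$ and $h$ would both factor through a map of $C$ of degree at
least two onto another smooth curve. That map would be unramified along
$F$, so it would identify two geometric points of $F$, and $h$ would take
the same value at both.

Choose $G$ and $f_0$ in $\cO$ with $dG=h\,dx$ and $df_0=h^2\,dx$. For
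$c\in k$, the function
$$f_c=f_0+2cG+c^2x\qquad\text{satisfies}\qquad df_c=(h+c)^2\,dx.$$
The differential $df_c$ has a pole of order $2m_P-v_P=e_P+1$ at $P$. Thus
$f_c$ is a Szeg\H o coordinate with poles of the required orders. It
remains to choose $c$ so that $f_c$ is simple.

The ramification points of $f_c$ in $U$ are the zeros of $h+c$. For all but
finitely many $c$, these zeros are simple, and then each has ramification
index three. At any one of them, $f_c$ has the same value as the function
$$V=f_0-2hG+h^2x,$$
which does not involve $c$. Direct differentiation gives
$dV=2(hx-G)\,dh$ and $d(hx-G)=x\,dh$. Hence
$$\frac{d^2V}{dh^2}=2x.$$
The field $k(h,V)$ is algebraic over $k(h)$, so it is preserved by $d/dh$.
It therefore contains $x$, and by (\ref{gen}) it is all of $K$. This means
that the map $(h,V)$ is one-to-one on the geometric points of $U$ outside a
finite set. If $-c$ is not a value of $h$ on that set, then $V$ takes
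distinct values at the zeros of $h+c$. So $f_c$ is simple for all but
finitely many $c$, and Theorem~\ref{thm2} is reduced to
Lemma~\ref{moments}.

To prove the lemma, suppose that $u\in\cO$ and that $u\,dx$ has a pole of
order $\mu+1\ge2g+2$ at some $P\in\Sigma$. We may lower this order by
subtracting the differential of a function whose only pole is at $P$, and
this does not affect the other poles. Hence each class in $H$ has a
representative $u$ for which the poles of $u\,dx$ have order at most
$2g+1$. It follows that $N$ is bounded, and that every class has a
representative with poles of bounded order.

Let $\xi_1,\dots,\xi_N$ be a basis of $H$, and let $\xi_0=0$. We construct
$w_0,\dots,w_N$ in $\cO$ so that $[x^jw_i]=\xi_j$ whenever $j\le i$. Take
$w_0=0$. Given $w_{i-1}$, choose $u_i\in\cO$, with poles of bounded order,
so that
$$(-1)^i\,i!\,[u_i]=\xi_i-[x^iw_{i-1}].$$
Then $w_i=w_{i-1}+\dee^iu_i$ has the required property, by (\ref{parts}).

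The coordinate ring $\cO/(x-a)$ of $F$ is an \'etale algebra over the
infinite field $k$, so it has a generator $\theta$. A generator takes
distinct values at the geometric points of $F$. By the Riemann-Roch
theorem, there is a $w\in\cO$, with poles of order at most $2g+\deg x$,
whose restriction to $F$ is $\theta-w_N$. Put
$$h_0=w_N+\frac{1}{(N+1)!}\,\dee^{N+1}\left((x-a)^{N+1}w\right).$$
Then $h_0=\theta$ on $F$, and (\ref{parts}) shows that $[x^jh_0]=\xi_j$ for
$0\le j\le N$. The poles of $h_0$ have bounded order, since $h_0$ was built
in a bounded number of steps from functions with poles of bounded order.
This proves the lemma.

\section{Existence of alternating covers}
\label{sec4}

We now prove Theorem~\ref{thm3}. The remaining obstacle is the class
$\delta(\Sigma)$, which need not be trivial. By (\ref{fiber}), however, the
same class can be made to appear as the discriminant of a fiber. We will
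cancel it by adding such fibers to $\Sigma$ and starting over.

Fix a non-constant $x\in K$. Divisors of degree at least $2g+1$ are very
ample and $k$ is infinite. So there are reduced effective divisors $D_1$
and $D_2$ over $k$ with
$$\deg D_1=(g+1)d\qquad\text{and}\qquad\deg D_2=(g+2)d,$$
which avoid each other, the zeros and poles of $dx$, and any further finite
set that we name in advance. Call a finite set $\Sigma$ {\it admissible\/}
if it contains $D_1$, $D_2$, and the zeros and poles of $dx$. Let
$\nu(\Sigma)$ be the sum of $\deg P$ over those $P\in\Sigma$ for which
$v_P$ is even. If $D$ is a reduced effective divisor disjoint from an
admissible set $\Sigma$, then $v_P=0$ on $D$, and so
\begin{equation}
\label{add}
\delta(\Sigma\cup D)=\delta(\Sigma)\disc D,\qquad\qquad
\nu(\Sigma\cup D)=\nu(\Sigma)+\deg D.
\end{equation}
Note also that $d$ divides $2\deg P$ for every closed point $P$, by the
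definition of $d$.

\begin{lem}
\label{degrees}
Suppose that $\Sigma$ is admissible. Every sufficiently large integer
$n\equiv\nu(\Sigma)\pmod{2d}$ is the degree of a simple Szeg\H o coordinate
with poles on $\Sigma$ and discriminant $\delta(\Sigma)$. How large $n$
must be depends only on $g$, $d$, $\deg x$, and $\deg\Sigma$.
\end{lem}

To see this, we apply Theorem~\ref{thm2} with the following orders. If
$P\in\Sigma$ is not in $D_1$ or $D_2$, let $e_P$ be the least positive
perfect square which is at least $e_0$ and has parity opposite to $v_P$.
Then $e_P^*=e_P$ is a square. Moreover, $e_P\equiv1\pmod4$ when $v_P$ is
even, and $e_P\equiv0\pmod 4$ when $v_P$ is odd. At all the points of
$D_i$, take $e_P=2s_i+1$, where $s_i\ge e_0$ is an integer. Since
$\deg D_i$ is even, Theorem~\ref{thm1} shows that the discriminant is
$\delta(\Sigma)$. The degree is
$$\sum_{P\in\Sigma}e_P\deg P=n'+2d\bigl((g+1)s_1+(g+2)s_2\bigr),$$
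where $n'$ does not depend on $s_1$ or $s_2$. We have
$n'\equiv\nu(\Sigma)\pmod{2d}$, because $2d$ divides $4\deg P$ for each
$P$. As $g+1$ and $g+2$ are relatively prime, $(g+1)s_1+(g+2)s_2$ takes
every sufficiently large value. The lemma follows.

Now let $\Sigma$ be admissible, and let $f$ be a function of least degree
among those supplied by Lemma~\ref{degrees}. The fibers of $f$ over points
of $k$ are disjoint from $\Sigma$ and from one another. Their degree is
congruent to $\nu(\Sigma)$ modulo $2d$, and by (\ref{fiber}), all but
finitely many are reduced and have discriminant $\delta(\Sigma)$. Adding
$j-1$ such fibers to $\Sigma$, we obtain from (\ref{add}) an admissible set
$\Sigma^{(j)}$ with
\begin{equation}
\label{mult}
\delta(\Sigma^{(j)})=\delta(\Sigma)^j\qquad\text{and}\qquad
\nu(\Sigma^{(j)})\equiv j\,\nu(\Sigma)\pmod{2d}.
\end{equation}
When $j=4$, the first of these is trivial and the second is zero modulo
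$2d$. Lemma~\ref{degrees} and Theorem~\ref{thm1}, applied to
$\Sigma^{(4)}$, now give an alternating cover of degree $n$ for every large
multiple $n$ of $2d$.

Suppose next that $C$ has a rational point $P_0$, so that $d=2$. Since
$(2g+1)P_0$ is very ample, we may take $x$ to be a local parameter at $P_0$
of degree at most $2g+1$. Choose $D_1$ and $D_2$ to avoid $P_0$, let
$\Sigma$ be the smallest admissible set, and form $\Sigma^{(4)}$ from fibers
which avoid $P_0$. Then $\Lambda=\Sigma^{(4)}\cup\{P_0\}$ is admissible,
$\delta(\Lambda)$ is trivial, and $\nu(\Lambda)\equiv1\pmod4$. By
(\ref{mult}), each $\Lambda^{(j)}$ has trivial $\delta$ and has
$\nu\equiv j\pmod4$. Applying Lemma~\ref{degrees} and Theorem~\ref{thm1}
for $j=1,2,3,4$, we obtain alternating covers of every large degree. All
the sets used here have degrees bounded in terms of $g$, so the threshold
depends only on $g$. This finishes the proof of Theorem~\ref{thm3}.

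Two features of this result cannot be dispensed with in general. The first
is the factor two in $2d$. On the real conic without real points, $d=2$.
Complex conjugation acts on an unramified real fiber of degree $n$ as a
product of $n/2$ transpositions, so an alternating cover must have $4\mid n$.

The second is the presence of even ramification, all of which we have placed
over $\infty$. If every ramification index of $f$ were odd, then half the
divisor of $df$ would be a theta characteristic defined over $k$ (compare
\cite{Se2,Fr}). The curve $y^2=p(x)$, where $p$ is a sextic with Galois
group $S_6$, has no such theta characteristic, since its sixteen theta
characteristics fall into Galois orbits of sizes six and ten.

\section{Properties of the maximal alternating extension}
\label{sec5}

In this section, $k$ is Hilbertian. We will use the following three
published results.

\begin{enumerate}
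\item[(a)] If $L$ is algebraic over an infinite field $k$, and every
geometrically integral affine plane curve defined over $k$ has an
$L$-rational point, then $L$ is PAC \cite[Theorem~11.2.3]{FJ}.
\item[(b)] A proper finite extension of a Galois extension of a Hilbertian
field of characteristic zero is Hilbertian (Weissauer; see
\cite[Theorem~13.9.1]{FJ}).
\item[(c)] Every finite embedding problem over a Hilbertian PAC field of
characteristic zero has a proper solution. If the field is countable, its
absolute Galois group is $\widehat F_\omega$ \cite{FV}.
\end{enumerate}

\noindent
We also recall that a compositum of distinct Galois extensions with
non-abelian simple groups has the direct product of those groups as its
Galois group. Given Theorem~\ref{thm3}, the argument follows the one for
symmetric groups in \cite{FJ,FV}.

Let $\Gamma$ be a geometrically integral affine plane curve over $k$, with
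smooth projective model $C$. For infinitely many $n\ge5$, there is an
alternating cover $f$ of degree $n$ on $C$. By Hilbert's irreducibility
theorem, there are infinitely many $t\in k$ for which $f^{-1}(t)$ is a
single closed point whose residue field has a normal closure with group
$A_n$. All but finitely many of these points map to $\Gamma$. Hence
$\Gamma$ has a point over $k^{\alt}$, and $k^{\alt}$ is PAC by (a).

If $k$ is countable, list these plane curves as $\Gamma_1,\Gamma_2,\dots$.
We may choose integers $5\le n_1<n_2<\cdots$ and Galois extensions
$L_{n_i}$ of $k$, with groups $A_{n_i}$, so that $\Gamma_i$ has a point over
$L_{n_i}$. For each remaining $n\ge5$, let $L_n$ be any Galois extension of
$k$ with group $A_n$. One exists because $A_n$ is the group of a regular
extension of $\Q(t)$ (see \cite{H} or \cite[\S4.5]{Se}). The compositum $L$
of all the $L_n$ has Galois group $\prod_{n\ge5}A_n$ over $k$, and it is PAC
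by (a). It is a proper finite extension of the compositum of the $L_n$ with
$n\ge6$, so it is Hilbertian by (b). Now (c) shows that
$\Gal(\bar k/L)\cong\widehat F_\omega$, and Theorem~\ref{thm4} is proved.

We turn to the three facts listed in \S\ref{intro}. Let $X$ be a
geometrically integral variety over $k$ of dimension $r\ge1$. By the
Matsusaka-Zariski form of Bertini's theorem (see \cite[\S10.5]{FJ}), there
are algebraically independent $t_1,\dots,t_{r-1}$ in $k(X)$ such that
$k(X)$ is a regular extension of $k_1=k(t_1,\dots,t_{r-1})$. So $k(X)$ is
the function field of a geometrically connected smooth projective curve
over $k_1$. Theorem~\ref{thm3} applies over $k_1$. For infinitely many $n$,
it yields a rational map $(t_1,\dots,t_{r-1},f)$ of degree $n$ from $X$ to
affine $r$-space with monodromy group $A_n$. The fibers over the points of a
suitable Hilbert subset of $k^r$ are closed points of the required kind.
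Hilbert subsets are Zariski dense, and the first fact follows.

The second fact holds because $\Gal(k^{\alt}/k)$ is a product of non-abelian
simple groups, and such a product has no non-trivial finite solvable
continuous quotient. For the third, let $L'$ be the compositum of all but
one of the alternating extensions that make up $k^{\alt}$. Then $L'$ is
Galois over $k$, and $k^{\alt}$ is a proper finite extension of $L'$. We may
therefore apply (b) and then (c).

\section{Alternating covers and ranks of abelian varieties}
\label{sec6}

The points that we have constructed can also be used to enlarge Mordell-Weil
groups.

\begin{thm}
\label{thm5}
Suppose that $B$ is a nonzero abelian variety over a number field $k$. For
every sufficiently large $n$, there are infinitely many pairwise
non-isomorphic extensions $L/k$ of degree $n$, with normal closures
$\widehat L$, such that $\Gal(\widehat L/k)=A_n$ and
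$$\rank B(L)>\rank B(k),\qquad\qquad\rank B(\widehat L)\ge\rank B(k)+n-1.$$
For elliptic curves, the lower bound on $n$ is an absolute constant.
\end{thm}

By Bertini's theorem, $B$ contains a smooth, projective, geometrically
connected curve $C$ over $k$ which passes through the origin. When $B$ is an
elliptic curve, we take $C=B$. Let $n\ge\max(n_0,5)$, with $n_0$ as in
Theorem~\ref{thm3}, and let $f$ be an alternating cover of degree $n$ on
$C$.

Let $Z$ be the curve of ordered pairs $(z,w)$ of distinct points lying in a
common unramified fiber of $f$. It is geometrically irreducible, since $A_n$
is doubly transitive. The map $(z,w)\mapsto z-w$ from $Z$ to $B$ is not
constant, because $z_1-z_2\ne z_1-z_3$ for three distinct points of a fiber.
Hence this map has finite fibers. The set $T$ of torsion points of $B$ of
degree at most $n^2$ over $k$ is finite, by Northcott's theorem. So for all
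but finitely many $t\in k$, no two distinct points of $f^{-1}(t)$ differ by
an element of $T$.

By Hilbert's irreducibility theorem, we may choose such a $t$ so that the
Galois group of $k$ acts as $A_n$ on the points $z_1,\dots,z_n$ of the
fiber. Put $L=k(z_1)$ and $\widehat L=k(z_1,\dots,z_n)$. The point
$z_1-z_2$ has degree at most $n^2$ and is not in $T$, so it has infinite
order. If $B(L)$ and $B(k)$ had the same rank, then some positive multiple
$mz_1$ would lie in $B(k)$. It would then equal its conjugate $mz_2$, which
is impossible. This proves the first inequality.

The differences $z_i-z_j$ span a nonzero subspace of
$B(\widehat L)\otimes\Q$ which is a quotient of the standard representation
of $A_n$. That representation is irreducible of dimension $n-1$. So the
subspace has dimension $n-1$ and meets $B(k)\otimes\Q$ only in zero, which
proves the second inequality.

Finally, the geometric monodromy group of $f$ is $A_n$, so the monodromy
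group remains $A_n$ over every finite extension $k'$ of $k$. Hilbert's
theorem then allows us to choose $t\in k$ so that $\widehat L$ is linearly
disjoint from $k'$. Taking $k'$ to be the compositum of the fields already
found, we obtain infinitely many fields $L$.

\end{document}
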